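\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{The Poisson greedy walk misses almost every point\\ in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The greedy walk on a homogeneous Poisson point process of $\R^d$ always jumps to the nearest point that it has not yet visited. Whether it visits all the points has been an open problem in every dimension $d\ge2$. We prove that it does not when $d$ is large. More precisely, for every $\alpha<1/2$ and $d\ge d_0(\alpha)$, the walk is almost surely at distance more than $n^\alpha$ from its starting point at all large times $n$. It therefore visits at most $R^{1/\alpha}$ points of a large ball of radius $R$. The proof is an induction on time. A transport argument shows that the walk cannot build dense clumps, and straight portions of its trail prevent it from retracing its steps.
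\end{abstract}

\section{Introduction}

Start from a point of a homogeneous Poisson point process in $\R^d$ and jump repeatedly to the nearest other point. The jumps never get longer, and the walk ends up oscillating between two mutual nearest neighbours \cite{HM}. Coupier, Dereudre and Le Stum \cite{CDL} proved that such trapping is a general feature of graphs in which every Poisson point has one outgoing edge: if the graph is local enough, and if loops can be created by adding points, then every forward branch ends on a loop. Similar conclusions were later reached for systems of stopped paths \cite{CDG} and for walks that jump to a neighbour of random rank \cite{BCGT}.

Forbidding loops changes the problem. The \emph{greedy walk}, a version of the tourist walk of the physics literature \cite{LMK}, jumps to the nearest point that it has not yet visited. Its forward branch is infinite by construction, and the question becomes whether this branch exhausts the process. This is the greedy walk problem of Bordenave, Foss and Last \cite{BFL}. On the line the answer is no, although it becomes yes if some points have to be visited twice \cite{RST}. For $d\ge2$ the problem is listed as open in \cite{BCGT}, and we know of no such dimension in which it had been decided. Theorem \ref{main} decides it in all sufficiently high dimensions.

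The heuristic is that the steps are almost independent in high dimension, so that the walk should be transient like a random walk. However, the walk has infinite memory and no known monotonicity, reversibility or renewal structure. Every finite pattern eventually appears along its trail, including large regions from which nearly all points have been removed, and inside such a region nothing is known about the next steps. Two scenarios must therefore be excluded. The walk might be caught by a dense clump of its own making and enlarge it forever. It might also turn around and follow its old trail backwards.

Our general plan is an induction on time in which the walk is restarted from places where its past is sparse. It comes from the work of Elboim and Sly on the interchange process \cite{ES}. The use of a capacity-type count to find places from which a self-interacting walk can escape is inspired by the work of Elboim and Kozma on once-reinforced random walk \cite{EK}. The idea of collecting many occasions for a finite modification, and of exploiting them through a transport argument, is that of \cite{CDL}. There the modification closes a loop, while here it sends the walk away for good.

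Two arguments are specific to this paper. The first shows that a dense clump, in whatever order it was built, offered many occasions to escape during its construction. The second shows that the trail contains many straight portions, called necks, and that the walk gets a new occasion to escape whenever it goes back through one of them. Both use the rotation invariance of the model.

The method gives no useful value of $d_0$, and says nothing about $d=2$ or $d=3$. Nor do we prove an invariance principle.

Section 2 describes the model and Section 3 states the results. Section 4 proves the main theorem from a statement on regeneration-like times, Theorem \ref{goodtimes}, which is proved in Section 5.

\section{The model}

\subsection{Notations}

We write $B(x,r)$ for the open Euclidean ball and $S(x,r)$ for the sphere. The Lebesgue measure $\vol$ is normalised so that $\vol B(x,r)=r^d$, and $\Pi$ is a Poisson point process with intensity $\vol$. Other intensities follow by scaling. Random rotations are Haar distributed. We use two standard facts.
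\begin{itemize}
\item[(S1)] The ball $B(c,R)$ covers at most a fraction $(R/\max\{r,|c-x|\})^{d-1}$ of $S(x,r)$.
\item[(S2)] The directions having cosine at least $a\in(0,1)$ with a given direction have normalised measure at most $(1-a^2)^{(d-1)/2}$. For $a=1/100$ and large $d$, this measure is at least $e^{-d/10^4}$.
\end{itemize}
We fix $1/3<\alpha<\alpha_1<\alpha_2<1/2$ and set
\[
\vartheta=10^{-4},\quad \kappa=10^{-2},\quad \tau=10^{-3},\quad \eta=10^{-7},\quad \eps=\eta/200,\quad \beta=100 .
\]
The constants $M,n_*,t_*,c,r_0,K,\lambda,J$ are chosen later, in this order, and depend only on $\alpha,\alpha_1,\alpha_2$. The dimension is chosen last, and all statements are understood for $d$ large enough.

\subsection{The greedy walk}

Let $X_0=0$, and let $X_k$ be the point of $\Pi\setminus\{X_1,\dots,X_{k-1}\}$ nearest to $X_{k-1}$. Set
\[
R_k=|X_k-X_{k-1}|,\quad B_k=B(X_{k-1},R_k),\quad D_k=B_1\cup\dots\cup B_k,\quad P_k=\{X_0,\dots,X_k\},
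\]
and $\F_k=\sigma(X_0,\dots,X_k)$. The \emph{overlap} at time $u$, up to time $t$, is
\[
H(u,t)=\vol\big(D_u\cap(B_{u+1}\cup\dots\cup B_t)\big).
\]
A \emph{fresh walk} $W$ is an independent copy of $X$, translated to a starting point specified by the context.

The balls of an arbitrary path $\gamma=(x_0,\dots,x_k)$, their union $D(\gamma)$ and the overlaps are defined in the same way. The path is \emph{admissible} if, for every $j$, the point $x_j$ lies in none of the first $j-1$ balls. By the Mecke formula \cite{LP}, $(X_1,\dots,X_k)$ has density
\[
p(\gamma)=e^{-\vol D(\gamma)}\,\mathbf 1\{\gamma\text{ is admissible}\}.
\]
If $\gamma'$ starts at the endpoint of $\gamma$, it follows that
\[
p(\gamma\gamma')=p(\gamma)\,p(\gamma')\,e^{\vol(D(\gamma)\cap D(\gamma'))}\,\mathbf 1\{\text{the steps of $\gamma'$ land outside }D(\gamma)\}.
\]
This gives the two comparisons on which the paper rests.

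\begin{lem}\label{compare}
Let $k$ be a finite stopping time, $W$ a fresh walk with $j$ steps from $X_k$, and $E$ an $\F_k$-measurable set of paths. Given $\F_k$,
\begin{itemize}
\item[(a)] $\P\big((X_k,\dots,X_{k+j})\in E\big)\ge\P\big(W\in E\text{ and }W_1,\dots,W_j\notin D_k\big)$;
\item[(b)] $\P\big((X_k,\dots,X_{k+j})\in E\text{ and }H(k,k+j)\le1\big)\le e\,\P(W\in E)$.
\end{itemize}
\end{lem}

Item (a) can be iterated. To bound from below the probability of some behaviour of $X$, we may concatenate independent fresh walks, each ended by a stopping rule, and keep only the outcomes for which the whole path is admissible.

Let each ball $B_k$ grow continuously from radius $0$ to radius $R_k$. An instant of this continuous evolution is called a \emph{moment}, while \emph{times} are integers. A location is \emph{swept} at the moment when it is first reached. When moments are measured by swept volume, the points $X_1,X_2,\dots$ are found at the jumps of a rate one Poisson process, each uniformly on the unexplored part of the current sphere. In particular the variables $\vol(B_k\setminus D_{k-1})$ are independent standard exponentials, so that
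\begin{equation}\label{radii}
\P\big(R_1,\dots,R_k\le(2k)^{1/d}\big)\ge\P(\vol D_k\le 2k)\ge1-e^{-k/4}.
\end{equation}

A random set of locations is \emph{predictable} if the membership of $z$ is decided by $z$ and by the history before $z$ is swept. For such a set, let $V$ be its swept volume and $N$ the number of points found in it, up to a given moment. We call $N+V$ its \emph{mass}. As a function of $V$, the count $N$ is a rate one Poisson process. Chernoff's bound then gives the following lemma.

\begin{lem}\label{mass}
For a predictable set and $a>0$, each of these events has probability at most $e^{-a/16}$:
\begin{itemize}
\item[(a)] at some moment, $N\ge a$ and $V\le a/2$;
\item[(b)] at some moment, $N+V\ge a$ and $N\le a/4$.
\end{itemize}
\end{lem}

\subsection{Good times and runs}

\begin{defin}
A family of balls is \emph{thin at $x$} if, for every $r\ge1/2$, at most $(1+r)^{\vartheta d}$ of them are within distance $r$ of $x$, and all of these have radius at most $2\sqrt r$.

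An admissible path \emph{starts well} if its balls are thin at its starting point and its first step has length at least $1/2$. It is \emph{clear} if its balls can be split into two families that are thin at its endpoint.

A time $u<n$ is \emph{good} for $(X_0,\dots,X_n)$ if $B_1,\dots,B_n$ are thin at $X_u$, $R_{u+1}\ge1/2$ and $H(u,n)\le1$.
\end{defin}

At a good time the past is clear, the future starts well, and Lemma \ref{compare}(b) applies to the future.

A \emph{run} with direction $\mathbf e$, a unit vector, is a path such that $|x_i-x_0-0.8\,i\,\mathbf e|<\tau$ for all $i$. A run is admissible and its steps have lengths in $(0.7,0.9)$. At most $3r+5$ of its balls are within distance $r$ of any given point, so they are thin at every point. From the formula for $p$,
\begin{equation}\label{run}
\P(\text{the first $j$ steps form a run with direction }\mathbf e)\ge(\tau/3)^{dj}.
\end{equation}

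\section{Results}

\begin{theo}\label{main}
For every $\alpha<1/2$ there are $d_0$ and $n_*$ such that, for $d\ge d_0$ and $n\ge n_*$,
\[
\P(|X_n|\le n^\alpha)\le n^{-100}.
\]
Consequently, for $\alpha\in(1/3,1/2)$ and $d\ge d_0$, almost surely the greedy walk visits at most $R^{1/\alpha}$ points of $B(0,R)$ for all large $R$. In particular it does not visit all the points of $\Pi$, and those that it visits have density zero.
\end{theo}

By the Mecke formula and stationarity, the almost sure conclusion holds simultaneously for the walks started from all the points of $\Pi$.

We prove the following three properties together, by induction on $n$.

\medskip\noindent\textbf{Exit property} $(\mathrm E_n)$. $\ \P\big(\max_{k\le n}|X_k|\ge n^{\alpha_2}/2\big)\ge0.9$.

\medskip\noindent\textbf{Good time property} $(\mathrm G_n)$. If $n\ge n_*$ then, with probability at least $1-n^{-2\beta}$, every interval of $\lceil n^\eta\rceil$ integers in $[0,n-1]$ contains a good time of $(X_0,\dots,X_n)$.

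\medskip\noindent\textbf{Distance property} $(\mathrm D_n)$. If $n\ge n_*$ then $\P(|X_n|\le n^\alpha)\le n^{-\beta}$.

\medskip
The main difficulty is contained in the next statement.

\begin{theo}\label{goodtimes}
If $d$ is large enough, independently of $n$, and if $(\mathrm E_j)$, $(\mathrm G_j)$ and $(\mathrm D_j)$ hold for all $j<n$, then $(\mathrm G_n)$ holds.
\end{theo}

\section{Proof of Theorem \ref{main}}

\subsection{Sketch of the proof}

\emph{From now on, $n$ is fixed and the three properties are assumed for all $j<n$.} No condition on $d$ will depend on $n$.

Section \ref{junctions} shows that a randomly rotated path that starts well can almost always be attached to a clear one. In Section \ref{pieces} we use this to concatenate a bounded number of independent isotropic pieces. These are almost orthogonal, which gives $(\mathrm E_n)$. In Section \ref{distance}, good times provide many attempts to leave a large ball, and isotropy makes a return from a distant good time very unlikely. This gives $(\mathrm D_n)$ from $(\mathrm G_n)$.

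\subsection{Junctions}\label{junctions}

Let $\gamma$ start well at $x$, and let $r_1\le r_2\le\dots$ be the distances from $x$ to its other points. They lie outside the first ball, and each lies on the boundary of its own ball. Hence
\begin{equation}\label{spread}
r_i\ge1/2\quad\text{and}\quad(1+r_i)^{\vartheta d}\ge i .
\end{equation}

\begin{lem}\label{junction}
Consider two families of balls that are thin at $x$, with no ball containing $x$. Let $\gamma$ start well at $x$. After a random rotation about $x$, the path $\gamma$ has a point in one of these balls with probability at most $e^{-d/2000}$.
\end{lem}

\begin{proof}
Let $r\ge1/2$ and let $B(c,R)$ be one of the balls meeting $S(x,r)$, so that $R\le2\sqrt r\le 3r$ and $R\le|c-x|\le4r$. A point $z$ of the intersection satisfies $2\langle z-x,c-x\rangle\ge r^2$, so the cosine of the angle at $x$ is at least $1/8$. We use (S2) for $r\le16$ and (S1) for $r>16$. In both cases the ball covers at most a fraction $(1+r)^{-25\vartheta d}$ of the sphere. By \eqref{spread}, the probability is at most
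\[
\sum_i2(1+r_i)^{-24\vartheta d}\le2\,(3/2)^{-22\vartheta d}\sum_i i^{-2}\le e^{-d/2000}.\qedhere
\]
\end{proof}

The next lemma is a direct consequence of (S1).

\begin{lem}\label{far}
Let $r\ge20^{10}$ and let $P$ be a set with at most $r^{d/10}$ points in $B(x,2r)$. A uniform point of $S(x,r)$ is within distance $20\sqrt r$ of $P$ with probability at most $r^{-d/4}$.
\end{lem}

\begin{lem}\label{start}
A fresh walk with $j<n$ steps starts well with probability tending to $1$ as $d\to\infty$, uniformly in $j$ and $n$.
\end{lem}

\begin{proof}
By \eqref{radii} and the distance property, the following hold with probability tending to $1$: $R_1\ge1/2$; $R_k\le1.01$ for $k\le d$; and $R_k\le k^{1/10}$ and $|X_k|\ge k^{1/3}$ for $d\le k\le j$. Then a ball $B_k$ with $k>d$ is within distance $r$ of the origin only if $k\le8r^3$, in which case $R_k\le2\sqrt r$. Finally $d+8r^3\le(1+r)^{\vartheta d}$ for all $r\ge1/2$.
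\end{proof}

\subsection{Concatenation of pieces}\label{pieces}

Choose $M$ such that $M^{1/2-\alpha_2}\ge7$ and $\P(\mathrm{Bin}(M,0.88)<M/2)\le0.01$.

For $t\ge t_*$ with $2t<n$, a \emph{$t$-piece} is a fresh walk from $0$ stopped as follows. Let $k$ be the minimum of $t$ and the exit time from $B(0,t^{\alpha_2}/2)$. The walk is stopped at the first time in $[k,2t]$ at which its balls are thin at its current position, or at time $2t$ if there is none. The law of a piece is rotation invariant.

A piece with endpoint $v$ is \emph{nice} if it starts well, its balls are thin at $v$, its steps are at most $t^\eta$, it stays in $B(0,t^{\alpha_2})$, and $|v|\ge t^{1/3}$. It is \emph{long} if moreover $|v|\ge t^{\alpha_2}/4$.

\begin{lem}\label{piece}
Let $t_*\ge n_*$ be large enough.
\begin{itemize}
\item[(a)] A $t$-piece is nice with probability at least $1-10^{-3}/M$, and long with probability at least $0.88$.
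\item[(b)] Let $A$ be a clear path with at most $t^6$ steps, each of length at most $t^\eta$. Attach to it a given nice $t$-piece, randomly rotated. The resulting path is admissible and clear with probability at least $1-2e^{-d/2000}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) We use Lemma \ref{start}, \eqref{radii}, $(\mathrm G_{2t})$ and $(\mathrm D_j)$ for $t\le j\le2t$. Outside an event of probability $10^{-3}/M$, the walk starts well, its steps are at most $t^\eta$, it is stopped at a thin position within $\lceil(2t)^\eta\rceil$ steps after $k$, and $|W_j|\ge t^{1/3}$ for $t\le j\le2t$. It then moves by at most $3t^{2\eta}$ after time $k$, and is nice. It is long if it exits $B(0,t^{\alpha_2}/2)$ by time $t$, which has probability at least $0.9$ by $(\mathrm E_t)$.

(b) Admissibility follows from Lemma \ref{junction}. By Lemma \ref{far}, outside an event of probability $t^{-d/12}$, the new endpoint is at distance at least $20t^{1/6}$ from the points of $A$. A ball of $A$ is then within distance $r$ of it only if $r\ge t^{1/6}$. For such $r$ we have $t^6\le(1+r)^{\vartheta d}$ and $t^\eta\le2\sqrt r$. So the balls of $A$ form one thin family, and those of the piece form another.
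\end{proof}

\begin{prop}\label{propE}
Property $(\mathrm E_n)$ holds.
\end{prop}

\begin{proof}
Suppose first that $n<2Mt_*$, and concatenate $n$ independent single steps. As $d\to\infty$ their lengths tend to $1$ and they become orthogonal. So with probability tending to $1$ the path is admissible and its endpoint has norm close to $\sqrt n$. Lemma \ref{compare}(a) concludes.

Otherwise let $t=\lfloor n/2M\rfloor$ and concatenate $M$ independent $t$-pieces, with displacements $v_1,\dots,v_M$. By Lemma \ref{piece}, with probability at least $0.98$ the result is admissible and at least $M/2$ pieces are long. Given their lengths, the $v_i$ have independent uniform directions. Thus $\sum_{i\ne j}\langle v_i,v_j\rangle$ is centred, with variance at most $\frac2d(\sum|v_i|^2)^2$, and $|\sum v_i|^2\ge\frac12\sum|v_i|^2$ with probability at least $1-8/d$. On these events, since $n\le3Mt$,
\[
\Big|\sum v_i\Big|\ge\sqrt M\,t^{\alpha_2}/8\ge n^{\alpha_2}/2 .
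\]
Lemma \ref{compare}(a) concludes again.
\end{proof}

\subsection{From good times to distance}\label{distance}

\begin{prop}\label{propD}
If $n_*$ is large enough, $(\mathrm G_n)$ implies $(\mathrm D_n)$.
\end{prop}

\begin{proof}
Let $t=\lceil(8n^{\alpha_1})^{1/\alpha_2}\rceil$. There is $a>0$ such that $t+n^\eta+1\le n^{1-2a}$ for $n\ge n_*$. Consider a time $k$ at which $(X_0,\dots,X_k)$ is clear. By $(\mathrm E_t)$ and Lemmas \ref{start}, \ref{junction} and \ref{compare}(a), the walk reaches distance $4n^{\alpha_1}$ from $X_k$ within $t$ steps with conditional probability at least $1/2$.

On the event of $(\mathrm G_n)$, the interval $[0,n/2]$ contains at least $n^a$ successive clear times spaced by at least $t$. So, outside a further event of probability $2^{-n^a}$, the walk leaves $B(0,2n^{\alpha_1})$ by time $3n/4$. If all steps are at most $n^\eta$, the next good time $u$ satisfies $|X_u|\ge n^{\alpha_1}$. For each $u$, Lemma \ref{compare}(b) and (S1) give
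\[
\P\big(|X_u|\ge n^{\alpha_1},\ H(u,n)\le1,\ |X_n|\le n^\alpha\big)\le e\,n^{-(\alpha_1-\alpha)(d-1)} .
\]
Together with \eqref{radii}, we obtain
\[
\P(|X_n|\le n^\alpha)\le n^{-2\beta}+2^{-n^a}+e^{-n/4}+e\,n^{1-(\alpha_1-\alpha)(d-1)}\le n^{-\beta}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}: conclusion}

It is enough to treat $\alpha\in(1/3,1/2)$. By Proposition \ref{propE}, Theorem \ref{goodtimes} and Proposition \ref{propD}, the three properties hold for all $n$. By the Borel--Cantelli lemma, almost surely $|X_n|>n^\alpha$ for all large $n$. Thus at most $R^{1/\alpha}\le R^3$ points of $B(0,R)$ are visited for large $R$, whereas this ball contains $(1+o(1))R^d$ points of $\Pi$.\qed

\section{Proof of Theorem \ref{goodtimes}}

We treat $n\le e^{Kd}$ directly in Section \ref{short}. For larger $n$, Section \ref{sparse} excludes dense clumps, and Sections \ref{necks} and \ref{end} construct good times that the walk cannot destroy by going back.

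\subsection{Short horizons}\label{short}

We use an inequality of Bobkov and Chistyakov \cite{BC}, which follows from the sharp Young inequality: \emph{a sum of $J$ independent random vectors of $\R^d$ whose densities are bounded by $1$ has a density bounded by $(e/J)^{d/2}$.}

\begin{prop}\label{propshort}
For every fixed $K$ and large $d$, property $(\mathrm G_n)$ holds for $n\le e^{Kd}$.
\end{prop}

\begin{proof}
Let $\lambda=e^{K/\vartheta}+2$ and let $J$ be a large integer. Let $\zeta$ be the first time $t$ such that $R_t>1.01$, or $|X_t-X_s|\le\lambda$ for some $s\le t-J$.

Suppose that $R,R'\le1.01$ and $|a-b|\ge R$. By the parallelogram identity, $B(a,R)\cap B(b,R')$ lies within distance $(R^2/4+R'^2/2)^{1/2}\le0.9$ of $(a+b)/2$. On $\{\zeta\ge t\}$ the ball $B(X_{t-1},1.01)$ meets at most $J$ earlier balls, and hence
\begin{equation}\label{smalloverlap}
\vol\big(B(X_{t-1},1.01)\cap D_{t-1}\big)\le J\,0.9^d .
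\end{equation}
It follows that $\P(\zeta\ge t,\,R_t>1.01)\le\exp(1-1.01^d)$.

On $\{\zeta\ge t,\,R_t\le1.01\}$, inequality \eqref{smalloverlap} also bounds the conditional density of the last $J$ steps $v_1,\dots,v_J$, given $\F_{t-J}$, by $2\prod_ie^{-|v_i|^d}$. Each factor is a probability density bounded by $1$. Therefore
\[
\P(\zeta\le n)\le n\exp(1-1.01^d)+2n^2\lambda^d(e/J)^{d/2}\le e^{-3\beta Kd}\le n^{-3\beta}
\]
if $J$ is large enough.

On $\{\zeta>n\}$, every $u<n$ satisfies $H(u,n)\le J^2\,0.9^d\le1$. The balls are also thin at $X_u$. Indeed, at most $2J+1$ of them are within distance $\lambda-2$ of $X_u$, and $n\le(1+r)^{\vartheta d}$ for $r\ge\lambda-2$. So $u$ is good as soon as $R_{u+1}\ge1/2$. The opposite inequality forces $\vol(B_{u+1}\setminus D_u)<2^{-d}$. The probability that this happens at $\lceil n^\eta\rceil$ consecutive times is at most $n2^{-dn^\eta}\le n^{-3\beta}$.
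\end{proof}

\subsection{Absence of dense clumps}\label{sparse}

From now on $n>e^{Kd}$. Set
\[
\rho=\big\lceil(d^{-1}\log n)^{1/200}\big\rceil .
\]
By taking $K$ large we ensure that $\rho\ge r_0$, where $r_0$ is a large constant. Let $\mathcal Z=d^{-1/2}\mathbb Z^d$. Every point of $\R^d$ is within distance $1/2$ of $\mathcal Z$.

\begin{defin}
The walk is \emph{sparse at time $k$} if $R_1,\dots,R_k\le2\rho$ and, for all $x\in\mathcal Z$ and all integers $r\ge\rho$, the ball $B(x,r)$ contains at most $r^{\vartheta d/3}$ points of $P_k$. We denote by $\sigma$ the first time at which it is not sparse.
\end{defin}

For $k<\sigma$, every ball of radius $r\ge\rho$ contains at most $r^{\vartheta d/2}$ points of $P_k$. This allows us to apply Lemma \ref{far} to $P_k$, with much room to spare.

\begin{prop}\label{propsparse}
$\P(\sigma\le n)\le n^{-3\beta}$.
\end{prop}

Fix $x\in\mathcal Z$ and an integer $r\ge\rho$ with $r^{\vartheta d/3}\le n+1$, so that $r^{31}<n$. Set
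\[
T=r^6,\qquad\ell=r^{8\eta}.
\]
A location $y$ is \emph{promising} for a set $D$ if, with probability at least $1/(100T)$, a fresh walk with $T$ steps from $y$ starts well and has all its points at distance at least $(1-\kappa/2)\ell$ from $D$. This property is preserved when $D$ decreases.

A location $z\in B(x,r^8)$, swept when the explored region is $D$, is an \emph{opportunity} if some $y$ with $|z-y|\le\ell+2\tau$ is promising for $D$ and satisfies $B(y,\ell)\cap D=\emptyset$. The opportunities form a predictable set.

\begin{lem}[A clump has offered many opportunities]\label{many}
If $s<\sigma$, the mass of the opportunities up to time $s$ is at least
\[
\tau^d\left(\frac{\vol(D_s\cap B(x,r))}{2T(\ell+1)^d}-1\right).
\]
\end{lem}

\begin{proof}
We fix the trajectory up to time $s$. For $y\in\R^d$, let $\mathfrak m(y)$ be the infimum of the moments at which the explored region meets $B(y,\ell)$, with $\mathfrak m(y)=\infty$ if $D_s$ does not meet this ball. If $\mathfrak m(y)<\infty$, let $D^y$ be the explored region at that moment. It is disjoint from $B(y',\ell)$ whenever $\mathfrak m(y')\ge\mathfrak m(y)$. Define
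\[
Y=\{y\in B(x,2r^7):\ \mathfrak m(y)<\infty\text{ and $y$ is promising for }D^y\}.
\]

Take $z\in D_s\cap B(x,r)$ and a fresh walk $W$ with $2T$ steps from $z$. With probability at least $0.9$, the following three statements hold.
\begin{itemize}
\item Its steps are at most $(4T)^{1/d}$, by \eqref{radii}.
\item Each of its points is within distance $r^{7\eta}\le\kappa\ell/2$ of its position at some good time, by $(\mathrm G_{2T})$.
\item Its points $W_j$, for $T\le j\le2T$, are at distance more than $\ell$ from $D_s$. Indeed $|W_j-z|\ge j^{1/3}\ge r^2$ for all these $j$ with high probability, by $(\mathrm D_j)$. Lemma \ref{far} then keeps $W_j$ at distance $20r>2\rho+\ell$ from $P_s$.
\end{itemize}
On this event, choose a good time $u$ that minimises $\mathfrak m(W_u)$, and put $y=W_u$. The minimum is finite because $z\in D_s$. So $u<T$ and $y\in B(x,2r^7)$. By minimality, every point of $W$ is at distance at least $(1-\kappa/2)\ell$ from $D^y$. Hence the $T$ steps following time $u$ realise the event in the definition of a promising location, and their overlap with the past of $W$ is at most $1$.

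By Lemma \ref{compare}(b), the probability that this happens for some $u<T$ at which $W_u$ is not promising for $D^{W_u}$ is at most $T\cdot e/(100T)\le0.03$. Therefore $\sum_{u<T}\P(W_u\in Y)\ge1/2$. Integrating over $z$ and using translation invariance, we get
\[
T\vol Y\ge\tfrac12\vol(D_s\cap B(x,r)).
\]

Now let $y\in Y$ with $|y|>\ell+1$. Every location of $B(y,\ell+2\tau)$ swept up to the moment $\mathfrak m(y)$ is an opportunity. Either one of them is a found point, or the ball growing at that moment is centred outside $B(y,\ell+2\tau)$ and tangent to $B(y,\ell)$. In the second case it contains a ball of radius $\tau$ included in $B(y,\ell+2\tau)$. In both cases the opportunities in $B(y,\ell+1)$ have mass at least $\tau^d$. Integrating over $y$ proves the lemma.
\end{proof}

\begin{lem}[An opportunity may be seized]\label{seize}
There is a constant $c>0$ with the following property. On the event that $k<\sigma$ and $X_k$ is an opportunity, with conditional probability at least $c^d\ell^{-d}/T$ given $\F_k$, the walk does not visit $B(x,r^8)$ at any time in $[k+r^{30},n]$.
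\end{lem}

\begin{proof}
We may assume $k+r^{30}\le n$. Let $y$ be as in the definition of an opportunity, and call $\ell-|z-y|$ the \emph{depth} of a location $z$. We construct a continuation of the walk in three stages and apply Lemma \ref{compare}(a).

\emph{Stage 1: entering the empty ball.} Start with a run directed towards $y$, with a large constant number of steps. All its steps land in $B(y,\ell)$, so outside $D_k$. It is clear and ends at a large constant depth. By \eqref{run}, its probability is at least $c_1^d$ for a constant $c_1>0$.

As long as the current depth $h$ is less than $\kappa\ell$, attach a $t$-piece, where $t$ is the largest integer with $t^{\alpha_2}\le h/5$. We require that the piece is long, that its displacement $v$ has cosine at least $\kappa$ with the direction of $y$, and that the path built since time $k$ remains admissible and clear. Such a piece stays in $B(y,\ell)$. We use the elementary inequality
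\begin{equation}\label{inward}
\big(a^2-2\kappa ab+b^2\big)^{1/2}\le a-\kappa b/2\qquad(0\le b\le\kappa a),
\end{equation}
with $a=\ell-h$ and $b=|v|\in[h/40,h/5]$. It shows that the depth is multiplied by at least $1+\kappa/80$.

Consequently, at most $9000\log h$ pieces have been used when the depth is $h$. Their parameters are nondecreasing and $t\ge(h/10)^2$, so the hypotheses of Lemma \ref{piece}(b) are met. By that lemma and (S2), each piece satisfies the requirements with conditional probability at least
\[
0.88\big(e^{-d/10^4}-2e^{-d/2000}\big)\ge e^{-d/9000}.
\]
Stage 1 thus succeeds with probability at least $c_1^d\ell^{-d}$. We condition on its outcome, a path $A$.

\emph{Stage 2: one free piece.} Attach one more $t$-piece $\pi$, with $t$ chosen by the same rule and no constraint on its direction. Note that $t\ge\kappa\ell\ge r^{7\eta}$. If $\pi$ is nice, it stays in $B(y,\ell)$ and its endpoint $y'$ has depth at least $0.8\kappa\ell$. The path $A\pi$ has at most $\ell^4\le r$ steps.

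\emph{Stage 3: leaving.} Attach a fresh walk running until time $n$, and denote by $\gamma_j$ its displacement after $j$ steps. With probability at least $1/(100T)$, its first $T$ steps would realise the event defining a promising location if they were started from $y$. Fix such steps. Since $|y'-y|\le(1-0.8\kappa)\ell$, the points $y'+\gamma_j$, $j\le T$, avoid $D_k$.

We claim that, with probability at least $1/2$ over $\pi$, this piece is nice and the path formed by $A$, $\pi$ and these $T$ steps is admissible. To see this, fix a nice shape for $\pi$ and rotate it at random.
\begin{itemize}
\item The path $A\pi$ is admissible with high probability, by Lemma \ref{piece}(b).
\item Seen from $y'$, the balls of $\pi$ are randomly rotated with respect to $\gamma$. So the $T$ steps avoid them with high probability, by Lemma \ref{junction}.
\item By (S1), a given point $y'+\gamma_j$ falls in a given ball of $A$ with probability at most $(t^\eta/t^{1/3})^{d-1}$. There are at most $r^7$ such pairs, and $t\ge r^{7\eta}$.
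\end{itemize}
This proves the claim. The requirements made so far in Stages 2 and 3 hold with probability at least $1/(200T)$.

Finally, fix a nice $\pi$ and consider the steps $j\ge T$. By $(\mathrm D_j)$ and Lemma \ref{far}, the probability that, for one of them, $|\gamma_j|<j^{1/3}$ or $y'+\gamma_j$ falls in $D_k\cup D(A\pi)$ is at most
\[
\sum_{j\ge T}\big(j^{-\beta}+j^{-d/12}\big)\le T^{-2}.
\]
So, with probability at least $1/(400T)$, the whole continuation is admissible and $|\gamma_j|\ge j^{1/3}$ for all $j\ge T$. From time $k+r^{30}$ on, the walk is then at distance at least $r^9$ from $y'$, hence outside $B(x,r^8)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propsparse}]
Only balls with centres in $\mathcal Z\cap B(0,n^2)$ and integer radii at most $n$ can matter, and there are at most $n^{4d}$ of them.

If $R_\sigma>2\rho$, then one of these balls, of radius $\rho$, lies in $B_\sigma$. All its Poisson points belong to $P_{\sigma-1}$, so there are at most $\rho^d/2$ of them. For a given ball this has probability at most $e^{-\rho^d/8}$.

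Otherwise some ball $B(x,r)$ as above contains at least $N=r^{\vartheta d/3}/2$ found points at time $s=\sigma-1$. By Lemma \ref{mass}(a), we may assume that $\vol(D_s\cap B(x,r))\ge N/2$. By Lemma \ref{many}, the opportunities up to time $s$ then have mass at least
\[
N'=(\tau/2)^d\ell^{-d}N/(8T).
\]
By Lemma \ref{mass}(b), we may assume that at least $N'/4$ of the points $X_1,\dots,X_s$ are opportunities.

Let $k_1<k_2<\dots$ be the times $k\le n$, $k<\sigma$, at which $X_k$ is an opportunity. By Lemma \ref{seize}, given $\F_{k_i}$, the time $k_{i+r^{30}}$ exists with probability at most $1-c^d\ell^{-d}/T$. So the probability that $B(x,r)$ is responsible for $\sigma\le n$ is at most
\[
e^{-N/16}+e^{-N'/16}+\big(1-c^d\ell^{-d}/T\big)^{N'/(8r^{30})}\le3\exp\big(-r^{\vartheta d/4}\big).
\]
The last inequality holds for $r\ge r_0$, because $\ell^{2d}=r^{16\eta d}$ and $\vartheta/3-16\eta>\vartheta/4$. Finally $\rho^{\vartheta d/4}\ge d^2\log n$ for large $d$, and a union bound concludes.
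\end{proof}

\subsection{Necks and exits}\label{necks}

Set $w=\rho^{10}$, $m=w^4$, $\delta=n^{-\eps}$ and $\theta=n^\eps$. Since $m\le2^{40}(d^{-1}\log n)^{1/5}$, we can choose $K$ so large that, for all $n>e^{Kd}$,
\begin{equation}\label{sizes}
(\tau/3)^{2dm}e^{-d}\ge2\delta,\qquad w^d\le n^\eps,\qquad100m\le n^{\eps/2}.
\end{equation}

\begin{defin}
A time $u\ge m$ is a \emph{neck} if $(X_{u-m},\dots,X_{u+m})$ is a run and $X_u,\dots,X_{u+m}$ are at distance at least $10w$ from $P_{u-m}$. The neck is \emph{intact} at time $t\ge u+m$ if $X_{u+m},\dots,X_t$ are at distance at least $3w$ from $P_u$. It is \emph{wide} at time $t$ if the same holds with $10w$ in place of $3w$.
\end{defin}

\begin{lem}\label{neckgood}
Suppose that $\sigma>n$. If the neck $u$ is intact at time $k-1<n$, then $H(u,k)\le1$. If it is intact at time $n$, then $u$ is a good time of $(X_0,\dots,X_n)$.
\end{lem}

\begin{proof}
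All radii are at most $2\rho<w$. So among $B_{u+1},\dots,B_k$, only $B_{u+1}$ and $B_{u+2}$ can meet $D_u$, and $H(u,k)\le2\cdot0.9^d$. If the neck is intact at time $n$, only balls of its run are within distance $2w$ of $X_u$. For $r>2w$, sparseness bounds the number of balls within distance $r$ by $(2r)^{\vartheta d/2}$, and their radii by $2\rho\le2\sqrt r$. Finally $R_{u+1}\ge0.7$.
\end{proof}

Let $\mathcal I$ be the event that, for all $j\le u<k\le n$,
\[
H(u,k)\le1\ \text{ and }\ |X_k-X_j|\le10w\quad\Longrightarrow\quad|X_k-X_u|<\theta .
\]
By Lemma \ref{compare}(b), (S1) and \eqref{sizes},
\begin{equation}\label{iso}
\P(\mathcal I^c)\le e\,n^3(10w/\theta)^{d-1}\le n^{-3\beta}.
\end{equation}
Together with Lemma \ref{neckgood}, this gives the following fact on $\mathcal I\cap\{\sigma>n\}$.
\begin{itemize}
\item[(N)] If a neck $u$ ceases to be wide, or ceases to be intact, at time $k\le n$, then $H(u,k)\le1$ and $|X_k-X_u|<\theta$.
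\end{itemize}

A location $z$, swept when the explored region is $D$, is \emph{exposed} if it lies in a ball $B(y,w)$ such that
\[
\vol\big((D\cap B(y,w))\setminus\mathcal R\big)\le\delta,
\]
where $\mathcal R$ is either empty or the union of the balls of one run already performed by the walk. The exposed locations form a predictable set, with the following property.
\begin{itemize}
\item[(X)] Suppose that $D_s\cap B(y,w)$ is empty or covered by the balls of one run performed by time $s$, and that $X_k\in B(y,w)$ for some $k>s$. Then the exposed locations of $B(y,w)$ swept between times $s$ and $k$ have mass at least $\delta$.
\end{itemize}
Indeed, either $X_k$ is exposed, or a volume $\delta$ of exposed locations was swept in $B(y,w)$ before it.

\begin{lem}[Exit]\label{exit}
Let $k+2m+j\le n$, and let $F$ be a set of paths with $j$ steps that is invariant under translations and rotations. Suppose that a fresh walk belongs to $F$ with probability at least $0.8$. On the event that $k<\sigma$ and $X_k$ is exposed, the following hold together with conditional probability at least $\delta/4$ given $\F_k$:
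\begin{itemize}
\item $u=k+m$ is a neck, and it is wide at time $u+m+j$;
\item the $j$ steps following time $u+m$ form a path of $F$.
\end{itemize}
\end{lem}

\begin{proof}
Let $y$ and $\mathcal R$ be as in the definition of an exposed location. Take a run with $2m$ steps from $X_k$ and rotate it at random. We make three requirements.
\begin{itemize}
\item Its direction has cosine at least $\kappa$ with the direction of $y$. This has probability at least $e^{-d/10^4}$. Its first $\lfloor\kappa w/2\rfloor$ steps then land in $B(y,w)$. This is obvious if $|X_k-y|\le w/2$, and otherwise follows from \eqref{inward}, since $0.4\kappa>\tau$.
\item It avoids $\mathcal R$. By Lemma \ref{junction}, this fails with probability at most $e^{-d/2000}$.
\item Each of its later points, being at a distance $r\ge\kappa w/3$ from $X_k$, is at distance at least $20\sqrt r>2\rho$ from $P_k$. By Lemma \ref{far}, this fails with probability at most $e^{-d}$.
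\end{itemize}
By rotation invariance, \eqref{run} and \eqref{sizes}, a fresh walk begins with such a run with probability at least $2\delta$. The points of a fresh walk are Poisson points, so it visits $(D_k\cap B(y,w))\setminus\mathcal R$ with probability at most $\delta$. Thus, with probability at least $\delta$, it begins with such a run and this run avoids $D_k$. The third requirement implies that $u$ is a neck, and that the endpoint $x'$ of the run is at distance at least $w^2$ from $P_u$.

Attach a fresh walk $\gamma$ with $j$ steps at $x'$. By Lemma \ref{start}, it starts well and belongs to $F$ with probability at least $3/4$. Fix such a shape and rotate it at random. By Lemma \ref{junction}, it avoids the balls of the run with high probability. A point of $\gamma$ at distance $r$ from $x'$ can be within $10w$ of $P_u$ only if $r\ge w^2/2$, and then $10w\le20\sqrt r$. By Lemma \ref{far} and \eqref{spread}, the probability that some point of $\gamma$ is within $10w$ of $P_u$ is at most
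\[
\sum_{i:\ r_i\ge w^2/2}r_i^{-d/4}\le(w^2/2)^{-d/5}\sum_ii^{-2}.
\]
So with probability at least $3/4$ over the rotation, the whole path is admissible and the neck remains wide. Lemma \ref{compare}(a) concludes.
\end{proof}

Set $T_1=\lceil n^{4\eps}\rceil$, $T_2=\lceil n^{100\eps}\rceil$ and $Q=\lceil n^{5\eps}\rceil$. A path with $T_2$ steps is \emph{rich} if it satisfies these two conditions:
\begin{itemize}
\item it has $Q$ necks that are wide at time $T_2$ and whose positions are at mutual distances at least $3\theta$;
\item from the beginning of the first of their runs on, it stays at distance at least $2m$ from its starting point.
\end{itemize}

\begin{lem}\label{rich}
A fresh walk with $T_2$ steps is rich with probability at least $0.8$.
\end{lem}

\begin{proof}
We argue with $X$ itself, and we may discard the complement of $\mathcal I\cap\{\sigma>n\}$. Let $\Delta=n^{6\eps}$, and consider the shells
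\[
\big\{z:\ \big|\,|z|-i\Delta\big|\le2w\big\},\qquad1\le i\le n^{20\eps}.
\]
By $(\mathrm E_{\lfloor T_2/2\rfloor})$, with probability at least $0.9$ the walk crosses all of them by time $T_2/2$. Each shell then contains a ball of radius $w$ centred at a visited point. By (X) with $s=0$, each shell contributes a mass at least $\delta$ to the predictable set of exposed locations lying in a shell where no exposed point has yet been found. By Lemma \ref{mass}(b), outside a negligible event, at least $n^{18\eps}$ shells contain an exposed point found by time $T_2/2$.

Let $k_1<k_2<\dots$ be the times before $\sigma$ at which a first exposed point is found in a shell. Steps are at most $2\rho$, so $k_1$ and all the differences $k_{i+1}-k_i$ exceed $T_1+2m$. By Lemma \ref{exit}, each $k_i+m$ is a neck that is wide at time $k_i+2m+T_1$, with conditional probability at least $\delta/4$ given $\F_{k_i}$. Each trial is decided before the next begins. So, outside a negligible event, at least $Q$ of those begun by time $T_2/2$ succeed. The corresponding necks are at mutual distances at least $\Delta-4w-2m\ge3\theta$.

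If one of these necks $u$ ceases to be wide at a time $k\le T_2$, then $k-u\ge T_1$. By (N), $H(u,k)\le1$ and $|X_k-X_u|<\theta\le(k-u)^{1/3}$. By Lemma \ref{compare}(b) and the distance property, such a pair $(u,k)$ exists with probability at most $eT_2^2T_1^{-\beta}$, which is negligible. Finally, the distance property gives $|X_j|\ge\theta\ge2m$ for all $j\in[T_1,T_2]$, outside an event of probability $T_2T_1^{-\beta}$.
\end{proof}

\subsection{Proof of Theorem \ref{goodtimes}: conclusion}\label{end}

By Proposition \ref{propshort}, only $n>e^{Kd}$ remains. We say that a \emph{block} starts at time $k$ if the event of Lemma \ref{exit} occurs with $j=T_2$ and with $F$ the set of rich paths. The block ends at time $S=k+2m+T_2$.

The $Q$ necks of the rich part are then necks of the whole walk, and are wide at time $S$. Indeed, the rich part stays at distance $10w$ from $P_{k+m}$. From its first neck on, it also stays at distance $2m$ from $X_{k+2m}$, hence at distance $10w$ from $X_{k+m},\dots,X_{k+2m}$.

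Let $L=\lceil n^{110\eps}\rceil$, and consider two more events.
\begin{itemize}
\item[$\mathcal A$:] For every $s\le n$, the exposed locations within distance $4w$ of $P_s$ that are swept between times $s$ and $n$ have mass less than $4n^{3\eps}$.
\item[$\mathcal B$:] For every $s\le n-2L$, if the exposed locations swept between times $s$ and $s+L$ have mass at least $n^{107\eps}$, then a block starts at some time in $(s,s+L]$.
\end{itemize}

\begin{lem}\label{AB}
$\P\big(\{\sigma>n\}\setminus(\mathcal A\cap\mathcal B)\big)\le n^{-3\beta}$.
\end{lem}

\begin{proof}
Fix $s$. Let $k_1<k_2<\dots$ be the times in $(s,n]$, before $\sigma$, at which an exposed point is found within $4w$ of $P_s$. Apply Lemma \ref{exit} with $j=n-k_i-2m$ and with $F$ the set of all paths. Given $\F_{k_i}$, the time $k_{i+2m}$ exists with probability at most $1-\delta/4$. So there are more than $n^{3\eps}$ such times with probability at most $\exp(-n^\eps)$. Lemma \ref{mass}(b) then gives the bound on the mass required in $\mathcal A$.

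For $\mathcal B$, by Lemma \ref{mass}(b) we may assume that $n^{107\eps}/4$ exposed points are found in $(s,s+L]$. Select such points successively, each at least $T_2+2m$ steps after the previous one. This yields at least $n^{6\eps}$ trials. By Lemmas \ref{exit} and \ref{rich}, each of them starts a block with conditional probability at least $\delta/4$. They all fail with probability at most $\exp(-n^\eps)$. A union bound over $s$ concludes.
\end{proof}

We now work on the event $\{\sigma>n\}\cap\mathcal I\cap\mathcal A\cap\mathcal B$. By Proposition \ref{propsparse}, \eqref{iso} and Lemma \ref{AB}, it has probability at least $1-3n^{-3\beta}\ge1-n^{-2\beta}$. The rest of the argument is deterministic.

\medskip\noindent\emph{Step 1: every block contains a neck that is intact at time $n$.}
Let $S$ be the end of the block, and let $u$ be one of its $Q$ necks. Suppose that $u$ ceases to be intact at time $k\in(S,n]$. Then
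\[
3w-2\rho\le\dist(X_k,P_u)<3w .
\]
The ball $B(X_k,w)$ is therefore disjoint from $D_u$. It is also disjoint from $B_{u+m+1},\dots,B_S$, because $u$ is wide at time $S$. So it meets $D_S$ only within the run of $u$. By (X), it contains a mass at least $\delta$ of exposed locations swept after time $S$, and these are within distance $4w$ of $P_S$.

By (N), $|X_k-X_u|<\theta$. The balls obtained in this way for different necks are thus disjoint. If all $Q$ necks ceased to be intact, the total mass would be at least $Q\delta>4n^{3\eps}$, which contradicts $\mathcal A$.

\medskip\noindent\emph{Step 2: if $S\le n-2L$ is either $0$ or the end of a block, then a block starts in $(S,S+L]$.}
If $S>0$, let $u$ be the neck given by Step 1 and set $P'=\{X_{u+1},\dots,X_S\}$. If $S=0$, set $P'=\{0\}$. In both cases $P'$ has at most $T_2$ points. Define
\[
Y=\big\{y:\ B(y,w)\text{ contains one of }X_{S+1},\dots,X_{S+L},\text{ and }\dist(y,P')\ge2w\big\}.
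\]
Since $u$ is intact, every $y\in Y$ is also at distance at least $2w$ from $P_u$. Hence $B(y,w)$ is disjoint from $D_S$. By (X), it contains a mass at least $\delta$ of exposed locations swept between times $S$ and $S+L$.

By sparseness, a ball of radius $w$ contains at most $w^{\vartheta d/2}$ visited points, so that
\[
\vol Y\ge Lw^d\,w^{-\vartheta d/2}-T_2(2w)^d .
\]
Integrating over $y\in Y$ and using \eqref{sizes}, we see that the exposed locations swept between times $S$ and $S+L$ have mass at least
\[
\delta\big(Lw^{-\vartheta d/2}-2^dT_2\big)\ge n^{107\eps}.
\]
The event $\mathcal B$ then provides the block.

\medskip
By Step 2 there are times $0=S_0<S_1<\dots$, with gaps at most $2L$ and continuing beyond $n-2L$, such that each interval $(S_i,S_{i+1}]$ contains a block. By Step 1 and Lemma \ref{neckgood}, each of these intervals contains a good time of $(X_0,\dots,X_n)$. Since $4L+1\le n^{200\eps}=n^\eta$, every interval of $\lceil n^\eta\rceil$ integers in $[0,n-1]$ contains one of them. This proves $(\mathrm G_n)$.\qed

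\end{document}
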